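\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\tG}{\widetilde G}
\newcommand{\tT}{\widetilde T}
\newcommand{\tB}{\widetilde B}
\newcommand{\tU}{\widetilde U}
\newcommand{\tK}{\widetilde K}
\newcommand{\tH}{\widetilde{\mathcal H}}
\newcommand{\Lg}[1]{{}^{L}#1}
\newcommand{\Tate}{\widehat H}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\semi}{^{\mathrm{ss}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
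\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{para}[equation]{}

\title[Conorms and Tate cohomology]{Lifting representations of $p$-adic reductive groups: Conorms and the functoriality conjecture of Treumann and Venkatesh}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a nonarchimedean local field of residual characteristic $p$, and $\tG$ a connected reductive $F$-group with an action of a group $\Gamma$ of prime order $\ell\neq p$. Put $G=(\tG^\Gamma)^\circ$. Treumann and Venkatesh conjectured that Tate cohomology realizes a Langlands functorial lifting from mod $\ell$ representations of $G(F)$ to those of $\tG(F)$. Feng proved this for the parameters of Fargues and Scholze when $\ell$ is large enough. His hypothesis excludes the bad primes, where most of the exotic liftings occur.

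We prove the functoriality conjecture for every $\tG$ and every $\ell\neq p$. The lifting is along a homomorphism of $L$-groups that extends the conorm of Adler and Lansky. We also show that every irreducible mod $\ell$ representation of $G(F)$ occurs in the Tate cohomology of an irreducible representation of $\tG(F)$, so that lifts always exist. As a consequence, the Glauberman correspondence on pro-$p$ subgroups gives congruences between parameters of representations in characteristic zero.
\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction}

Suppose that a finite group $\Gamma$ acts on a connected reductive group $\tG$, preserving a Borel subgroup and a maximal torus in it, and let $G=(\tG^\Gamma)^\circ$. Adler and Lansky \cite{AL1} attach to this situation a \emph{conorm}, which sends semisimple classes in the dual group $G^\wedge$ to semisimple classes in $\tG^\wedge$. Over a finite field, it lifts Lusztig series from $G$ to $\tG$. In \cite{AL2} they show that the conorm often comes from a morphism $G^\wedge\to\tG^\wedge$, and they tabulate the cases in which they know of no such morphism. The simplest is $\Sp_{2n}\subset\GL_{2n}$, where one would need a map from $\SO_{2n+1}$ to $\GL_{2n}$. Their motivation is $p$-adic. They expect tame actions on $p$-adic groups to determine liftings of representations, related to liftings for finite groups, with base change as one example.

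When $\Gamma$ has prime order $\ell$, there is a candidate for this lifting if one takes coefficients in $k=\overline{\mathbb F}_\ell$. Let the ground field $F$ be a nonarchimedean local field of residual characteristic $p\ne\ell$. An irreducible smooth $k$-representation $\Pi$ of $\tG(F)$ whose class is $\Gamma$-stable extends uniquely to $\tG(F)\rtimes\Gamma$. Its Tate cohomology groups $\Tate^0(\Gamma,\Pi)$ and $\Tate^1(\Gamma,\Pi)$ are then representations of $G(F)$. Treumann and Venkatesh \cite[Conjecture 6.3]{TV} predicted that their constituents are related to $\Pi$ by Langlands functoriality. Following Feng \cite{F2}, we read this as a statement about the semisimple parameter $\varphi_\pi$ that Fargues and Scholze \cite{FS} attach to each irreducible representation $\pi$.

We prove this statement with no further hypothesis on $F$, $\tG$, $\ell$, or the action. More precisely, we construct a homomorphism $\psi\colon\Lg G\to\Lg\tG$ over $\mathbb F_\ell$ that agrees with the conorm on dual tori, and show the following. First (Theorem \ref{thm:main}), if $\pi$ is an irreducible subquotient of $\Tate^i(\Gamma,\Pi)$, then
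\begin{equation}\label{eq:main}
\varphi_{\Pi^{(\ell)}}=(\psi\circ\varphi_\pi)\semi ,
\end{equation}
where $\Pi^{(\ell)}$ is the twist of $\Pi$ by the Frobenius automorphism of $k$. Second (Theorem \ref{thm:exist}), every irreducible $k$-representation $\pi$ of $G(F)$ occurs in $\Tate^0(\Gamma,\Pi)$ for some such $\Pi$. Thus every $\pi$ has a functorial lift along $\psi$. The lift is tied to finite groups at every depth: if $\pi$ contains a given representation of a pro-$p$ subgroup $\tK^\Gamma$, then $\Pi$ contains its Glauberman correspondent on $\tK$. This has consequences in characteristic zero (Corollary \ref{cor:types}).

Let us describe what was known. Treumann and Venkatesh proved a global counterpart of their conjecture, for Hecke eigenvalues. They also constructed the homomorphism of $L$-groups case by case, for simply connected $\tG$ and semisimple $G$, with three exceptions in type $E_6$. Cases of the local conjecture for base change are treated in \cite{R,F1}. The closest result to ours is that of Feng \cite{F2}, who proves \eqref{eq:main} when $\ell$ exceeds a bound that depends on the root systems. He constructs a functor between Satake categories by lifting objects from the Tate category of Treumann \cite{T}. The lifting uses parity sheaves, and the bound ensures that these correspond to tilting modules. This can fail at bad primes \cite{JMW}. Yet the bad primes are central here, since outer automorphisms of absolutely simple groups that have prime order have order $2$ or $3$. For example, the hypothesis excludes $\Sp_{2n}\subset\GL_{2n}$ for $n\geq2$, $G_2\subset\mathrm{Spin}_8$, and $F_4\subset E_6$.

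We borrow three ideas from Feng: to apply Smith theory to the tensor norm of a Satake sheaf, to compute the result using constant terms, and to compare excursion operators through the Brauer homomorphism. Our new step is to avoid lifting anything from the Tate category. We restrict the norm to the Grassmannian of $G$ and take derived $\Gamma$-invariants. In high degrees, the perverse cohomology sheaves of this complex lie in the Satake category, for every $\ell$. We do not show that the complex is the sum of these sheaves, and we do not need to. An excursion operator begins and ends at the unit object, and there the perverse filtration does split. This also spares us from applying Smith theory to spaces of shtukas.

Our results concern semisimple parameters only, so they say nothing about the lifting of families that is proposed in \cite{AL2}. The conjecture in \cite{TV} also has a finiteness part, for which see \cite{DN}. Of that part we recover only admissibility (Lemma \ref{lem:brauer}).

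\textbf{Outline.}
In \S\ref{sec:prelim}, we fix notation and state the results of \cite{FS} that we use. In \S\ref{sec:fixed}, we apply Smith theory to constant terms. In \S\ref{sec:psi}, we use this to construct a functor between Satake categories, and thus obtain $\psi$. The heart of the paper is \S\ref{sec:exc}, where we compare excursion operators on the two groups. We deduce \eqref{eq:main} in \S\ref{sec:tate}. Finally, in \S\ref{sec:exist}, we prove that lifts exist, pass to $\ell$-groups and to characteristic zero, and give examples.

\section{Notation and preliminaries}\label{sec:prelim}

Let $F$ have residue field of order $q$, Weil group $W_F$, and absolute Galois group $\Gal(F)$. Put $\Lambda=\mathbb F_\ell$. All sheaves are \'etale sheaves of $\Lambda$-modules, and all representations of $p$-adic groups are smooth.

\begin{para}[The group action]\label{para:action}
Let $\Gamma=\langle\sigma\rangle$ have order $\ell$ and act on $\tG$ by $F$-automorphisms, possibly trivially. Put $G^+=\tG^\Gamma$ and $G=(G^+)^\circ$. Since $\ell$ is invertible in $F$, the following hold (see \cite[\S\S7--8]{St} and \cite[Proposition 3.5]{AL1}). The group $G$ is reductive. The centralizer in $\tG$ of a maximal $F$-torus $T\subseteq G$ is a maximal torus $\tT$, and $X_*(T)=X_*(\tT)^\Gamma$. Over a finite Galois extension $F'/F$ that splits $\tT$, there is a $\Gamma$-stable Borel subgroup $\tB=\tT\tU$. The group $\tU^\Gamma$ is connected, and $B=T\tU^\Gamma$ is a Borel subgroup of $G$.

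Fix these choices, and let $2\rho$ and $2\widetilde\rho$ denote the sums of the positive roots of $G$ and $\tG$. The \emph{conorm} $T^\wedge\to\tT^\wedge$ is the homomorphism whose effect on characters is
\[
X_*(\tT)\longrightarrow X_*(T),\qquad \lambda\longmapsto\textstyle\sum_{j=0}^{\ell-1}\sigma^j\lambda .
\]
\end{para}

\begin{para}[Tate cohomology]\label{para:tate}
Let $\Tr=\sum_j\sigma^j$. For a $\Lambda[\Gamma]$-module $M$, put
\[
\Tate^0(\Gamma,M)=\ker(1-\sigma)/\operatorname{im}\Tr,\qquad
\Tate^1(\Gamma,M)=\ker\Tr/\operatorname{im}(1-\sigma).
\]
Fix a generator $u$ of $H^2(\Gamma,\Lambda)$. Its powers identify $H^{n}(\Gamma,M)$ with $\Tate^0(\Gamma,M)$ for all even $n>0$.

Suppose that $A$ is a $\Gamma$-equivariant complex, bounded below, on a space with trivial $\Gamma$-action. We write $A^{h\Gamma}$ for its derived invariants. This is the totalization of the periodic complex $A\to A\to A\to\cdots$, and in any bounded range of degrees it is computed by a finite part of that complex. Therefore it commutes with pullbacks, and with the direct images used below.
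\end{para}

\begin{para}[Satake categories]\label{para:satake}
Let $H$ be a connected reductive $F$-group, and $I$ a finite set. Write $D$ for the space $\mathrm{Div}^1$ of \cite{FS}, taken over $\overline{\mathbb F}_q$. Let $\Gr^I_H\to D^I$ be the Beilinson--Drinfeld Grassmannian, and $\Hk^I_H$ the local Hecke stack. Both are functorial in $H$. Bounded parts of $\Gr^I_H$ are proper over $D^I$, and all complexes that we consider on $\Hk^I_H$ have bounded support.

Such complexes carry a relative perverse $t$-structure, for which pullback on the base is $t$-exact \cite[VI.7.1, VI.7.4]{FS}. We denote its cohomology functors by $\pH^n$ and its truncations by $\tau^{\le n},\tau^{\geq n}$. The Satake category $\Sat^I_H$ consists of the perverse sheaves that are universally locally acyclic over $D^I$.

By \cite[VI.0.2, VI.11.1]{FS}, there is an equivalence $V\mapsto\mathcal S_V$ from finite-dimensional representations of $(\Lg H)^I$ to $\Sat^I_H$, such that the total cohomology of $\mathcal S_V$ is the local system $V$ on $D^I$. Here $\Lg H=H^\wedge\rtimes\Gal(F)$ is an affine group scheme over $\Lambda$, and the action on the pinning of $H^\wedge$ has a cyclotomic twist. A choice of $\sqrt q\in k$ removes the twist and gives the usual $L$-group. The equivalence has the following properties \cite[VI.9--VI.11]{FS}.
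\begin{enumerate}[(a)]
\item Restriction to the diagonal $D\subset D^I$ corresponds to restriction to the diagonal subgroup $\Lg H$.
\item Suppose $I=I_1\sqcup I_2$. Over the \emph{disjoint locus}, where the legs in $I_1$ avoid those in $I_2$, we have $\mathcal S_{V_1\boxtimes V_2}=\mathcal S_{V_1}\boxtimes\mathcal S_{V_2}$. Restriction to this locus is fully faithful on $\Sat^I_H$.
\item Fix a geometric point $x$ of $D$, and view it as a point of each $D^I$. The morphisms between the pullbacks of $\mathcal S_V$ and $\mathcal S_{V'}$ to the fibre over $x$ are the maps $V\to V'$ that commute with the diagonal $H^\wedge$.
\end{enumerate}
By transport of structure, $\Gamma$ acts on $\Lg\tG$, fixing $\Gal(F)$ pointwise. Representations of $(\Lg\tG)^I\rtimes\Gamma$ then correspond to $\Gamma$-equivariant objects of $\Sat^I_{\tG}$.
\end{para}

\begin{para}[Constant terms]\label{para:ct}
Let $D'\to D$ be the Galois cover attached to $F'$, and lift $x$ to $D'$. Let $D'_I\subset(D')^I$ be the open set on which two legs agree whenever their images in $D$ agree. It contains the diagonal, and is an \'etale cover of $D^I$. Over $D'_I$, the Grassmannians of $G$ and $\tG$ are those of the corresponding split $F'$-groups.

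For $\nu\in X_*(T)$, let $\Gr_{B,\nu}$ be the part of the Grassmannian of $B$ where the relative positions of the induced $T$-bundle add up to $\nu$. It is locally closed in the Grassmannian of $G$ \cite[VI.3.1]{FS}. For a complex $A$ on $\Hk^I_G$, let $c_\nu(A)$ be the direct image with compact support, to $D'_I$, of the pullback of $A$ to $\Gr_{B,\nu}$. We need three facts.
\begin{enumerate}[(a)]
\item The functor $c(A)=\bigoplus_\nu c_\nu(A)[\langle2\rho,\nu\rangle]$ is $t$-exact \cite[VI.7.4]{FS}.
\item A perverse sheaf $A$ lies in $\Sat^I_G$ if and only if $c(A)$ is a local system of finite rank \cite[VI.6.4]{FS}.
\item We have $c_\nu(\mathcal S_V)=V_\nu[-\langle2\rho,\nu\rangle]$, where $V_\nu$ is the weight space for the diagonal $T^\wedge$. This is compatible with base change and with the K\"unneth formula \cite[VI.7.10, VI.9.6, VI.11]{FS}.
\end{enumerate}
Define $\widetilde c_\nu$ in the same way for $\tG$ and $\tB$. Since $\tB$ is $\Gamma$-stable, the isomorphism in (c) for $\tG$ respects the action of $\Gamma$.
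\end{para}

\begin{para}[Hecke operators]\label{para:hecke}
Pullback along $D^I\to[*/W_F^I]$ is fully faithful on derived categories, and remains so after taking a product with another stack \cite[IV.7.1, IV.7.2]{FS}. Call an object of its essential image \emph{lisse}. Lisse complexes are stable under cones, summands, and truncations. The stalk at $x$ of a lisse sheaf is a representation of $W_F^I$, and \emph{every} morphism between lisse sheaves is equivariant on this stalk.

Let $j\colon[*/H(F)]\to\Bun_H$ be the open stratum of trivial bundles. Let $f\colon Y_H\to D^I$ be the space of modifications of the trivial bundle. It comes with maps $a\colon Y_H\to\Bun_H$ and $b\colon Y_H\to\Hk^I_H$. For a $\Lambda$-representation $M$ of $H(F)$ and a complex $A$ on $\Hk^I_H$, put
\[
\Phi_M(A)=Rf_*(a^*j_!M\otimes b^*A).
\]
Since $f$ is proper on the support, this commutes with base change. The complex $\Phi_M(\mathcal S_V)$ is the fibre at the trivial bundle of the Hecke operator for $V$ applied to $j_!M$. It is lisse \cite[\S IX.2]{FS}. (In \emph{loc.\ cit.}, $\sqrt q$ is adjoined to the coefficients; our complex is a summand of the one considered there.) For the trivial representation $\mathbf 1$, the complex $\Phi_M(\mathcal S_{\mathbf 1})$ is the constant sheaf $M$.
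\end{para}

\begin{para}[Excursion operators and parameters]\label{para:exc}
An \emph{excursion datum} for $H$ is a tuple $\dd=(I,V,\alpha,\beta,\gamma)$. Here $V$ is a representation of $(\Lg H)^I$, the maps $\alpha\colon\mathbf 1\to V$ and $\beta\colon V\to\mathbf 1$ commute with the diagonal $H^\wedge$, and $\gamma=(\gamma_i)\in W_F^I$. The composite
\[
M\xrightarrow{\ \alpha\ }\Phi_M(\mathcal S_V)_x\xrightarrow{\ \gamma\ }\Phi_M(\mathcal S_V)_x\xrightarrow{\ \beta\ }M
\]
is natural in $M$. Thus it is an element $z_\dd$ of the Bernstein center of $H(F)$ over $\Lambda$, and it also acts on $k$-representations.

For a parameter $\varphi\colon W_F\to\Lg H(k)$, put $\dd(\varphi)=\beta\circ(\varphi(\gamma_i))_i\circ\alpha\in k$. We have $\dd(\varphi)=\dd(\varphi\semi)$, and these values determine $\varphi\semi$ up to conjugacy under $H^\wedge(k)$ \cite[VIII.3.8, \S VIII.4]{FS}. Data defined over $\Lambda$ suffice for this, because invariants commute with field extension. The parameter $\varphi_\pi$ of an irreducible $k$-representation $\pi$ is characterized by the property that each $z_\dd$ acts on $\pi$ by $\dd(\varphi_\pi)$ \cite[IX.4.1, IX.7.1]{FS}. Let $\pi^{(\ell)}$ be the extension of scalars of $\pi$ along $t\mapsto t^\ell$. Since $z_\dd$ is defined over $\Lambda$, we have
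\begin{equation}\label{eq:frob}
\dd(\varphi_{\pi^{(\ell)}})=\dd(\varphi_\pi)^\ell .
\end{equation}
\end{para}

\section{Fixed points and constant terms}\label{sec:fixed}

The inclusion of $G$ in $\tG$ gives a $\Gamma$-equivariant map $\iota\colon\Hk^I_G\to\Hk^I_{\tG}$, where $\Gamma$ acts trivially on the source. The corresponding map of Grassmannians is a monomorphism, is proper on bounded parts, and has bounded preimages of bounded sets. Thus it is a closed immersion.

\begin{lem}\label{lem:fixed}
Over $D'_I$, the $\Gamma$-fixed geometric points of $\Gr^I_{\tG}$ are those of $\Gr^I_G$. For $\nu\in X_*(T)$, we have $\Gr_{\tB,\nu}\cap\Gr^I_G=\Gr_{B,\nu}$.
\end{lem}

\begin{proof}
Both statements can be checked on geometric points, and there the Grassmannian is a product over the distinct legs. So we need only consider $\tG(L)/\tG(O)$, where $O$ is a complete discrete valuation ring containing $F'$, with uniformizer $\xi$ and fraction field $L$. By the Iwasawa decomposition, this set is the disjoint union of the sets
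\[
\lambda(\xi)\cdot\tU(L)/\tU(O),\qquad\lambda\in X_*(\tT),
\]
which $\Gamma$ permutes through its action on $\lambda$. A fixed point therefore has $\lambda\in X_*(T)$. The group $\tU(O)$ has a finite $\Gamma$-stable filtration whose quotients are abelian and uniquely $\ell$-divisible, so $H^1(\Gamma,\tU(O))$ is trivial. Thus the fixed points in the piece indexed by $\lambda$ are $\lambda(\xi)\cdot\tU^\Gamma(L)/\tU^\Gamma(O)$. These are precisely the pieces of the Iwasawa decomposition for $G$.
\end{proof}

The next result is the localization theorem of Smith theory (cf.\ \cite{T,F2}). We recall the proof, to make clear that it holds for every $\ell\ne p$.

\begin{prop}\label{prop:smith}
Let $A$ be a bounded $\Gamma$-equivariant complex on $\Hk^I_{\tG}$, and let $\nu\in X_*(T)$. Then the restriction map
\[
\widetilde c_\nu(A)^{h\Gamma}\longrightarrow c_\nu(\iota^*A)^{h\Gamma}=c_\nu\bigl((\iota^*A)^{h\Gamma}\bigr)
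\]
is an isomorphism on cohomology sheaves in all sufficiently large degrees.
\end{prop}

\begin{proof}
Work over $D'_I$. Choose a bounded, closed, $\Gamma$-stable subspace of $\Gr^I_{\tG}$ containing the support of $A$, and let $g\colon X\to D'_I$ be the complement in it of $\Gr^I_G$. Restrict $A$ to $\Gr_{\tB,\nu}$, extend by zero, and restrict to $X$, obtaining $A'$. By Lemma \ref{lem:fixed}, the fibre of our map is $(Rg_!A')^{h\Gamma}$, and $\Gamma$ acts freely on $X$.

Thus $X\to X/\Gamma$ is a finite \'etale torsor, and $A'$ descends to a bounded complex $A''$. The map $\bar g\colon X/\Gamma\to D'_I$ inherits from $g$ the properties of being partially proper, representable in locally spatial diamonds, and of finite transcendence dimension. Hence $R\bar g_!$ has finite cohomological dimension \cite[\S22]{S}. It follows that $(Rg_!A')^{h\Gamma}=R\bar g_!A''$ is bounded.
\end{proof}

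\section{The conorm as a homomorphism of $L$-groups}\label{sec:psi}

\begin{para}[Tensor norms]\label{para:norm}
Let $V$ be a representation of $(\Lg\tG)^I$. Define a representation $NV$ of $(\Lg\tG)^I\rtimes\Gamma$ on $V^{\otimes\ell}$ by letting $g$ act on the $j$th factor through $\sigma^{-j}(g)$, and letting $\sigma$ shift the factors cyclically. A basis of $V$ gives a basis of $NV$, which $\Gamma$ permutes freely apart from the pure powers. Therefore $v\mapsto v^{\otimes\ell}$ induces a natural $\Lambda$-linear isomorphism
\begin{equation}\label{eq:diag}
V\xrightarrow{\ \sim\ }\Tate^0(\Gamma,NV)=\bigoplus_{\nu\in X_*(T)}\Tate^0\bigl(\Gamma,(NV)_\nu\bigr).
\end{equation}
It carries $V_\lambda$ into the summand with $\nu=\sum_j\sigma^j\lambda$. It is compatible with tensor products and with the action of $\Gal(F')^I$.
\end{para}

\begin{defn}
Put $Q(V)=(\iota^*\mathcal S_{NV})^{h\Gamma}$. This is a complex on $\Hk^I_G$, bounded below.
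\end{defn}

The parities of $\langle2\rho,\nu\rangle$ and $\langle2\widetilde\rho,\nu\rangle$ define locally constant functions on $\Hk^I_G$ and $\Hk^I_{\tG}$ \cite[\S VI.9]{FS}. Let $\varepsilon\in\{0,1\}$ be their difference modulo $2$, a locally constant function on $\Hk^I_G$. Write $Q(V)=Q^0(V)\oplus Q^1(V)$ according to its value.

\begin{prop}\label{prop:perverse}
For all large $n$, the sheaf $\pH^nQ(V)$ lies in $\Sat^I_G$. For large even $n$, cup product with $u$ identifies the sheaves
\[
\Psi(V)=\Psi^0(V)\oplus\Psi^1(V),\qquad \Psi^\varepsilon(V)=\pH^{n+\varepsilon}Q^\varepsilon(V),
\]
with one another. There is a natural isomorphism $\eta_V\colon V\to c(\Psi(V))$ of local systems on $D'_I$.
\end{prop}

\begin{proof}
Only finitely many $\nu$ contribute. By \S\ref{para:ct}(a), Proposition \ref{prop:smith}, and \S\ref{para:ct}(c) in turn, for large $n$ we have
\begin{align*}
c\bigl(\pH^nQ(V)\bigr)
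&=\bigoplus_{\nu}\mathcal H^{n+\langle2\rho,\nu\rangle}\bigl(c_\nu Q(V)\bigr)
=\bigoplus_{\nu}\mathcal H^{n+\langle2\rho,\nu\rangle}\bigl(\widetilde c_\nu(\mathcal S_{NV})^{h\Gamma}\bigr)\\
&=\bigoplus_{\nu}H^{n+\langle2\rho-2\widetilde\rho,\nu\rangle}\bigl(\Gamma,(NV)_\nu\bigr),
\end{align*}
where $\nu$ runs over $X_*(T)$. This is a local system of finite rank, so the first statement follows from \S\ref{para:ct}(b). Cup product with $u$ is an isomorphism on the last expression, and $c$ is faithful and exact on $\Sat^I_G$. This proves the second statement. For $\Psi(V)$, the degree of group cohomology that occurs is even for every $\nu$, by the definition of $\varepsilon$. So $c(\Psi(V))=\Tate^0(\Gamma,NV)$, and we take $\eta_V$ to be \eqref{eq:diag}.
\end{proof}

Using the stalk of $\eta_V$ at $x$, we may write $\Psi(V)=\mathcal S_{V^\flat}$, where $V^\flat$ is a representation of $(\Lg G)^I$ whose underlying vector space is $V$.

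\begin{lem}\label{lem:flat}
\
\begin{enumerate}[(a)]
\item A morphism $\alpha\colon V\to V'$ induces a morphism $V^\flat\to V'^\flat$, which equals $\alpha$ as a linear map. If $\alpha$ only commutes with the diagonal $\tG^\wedge$, then $\alpha^{\otimes\ell}$ still induces morphisms $Q(V)\to Q(V')$ and $\Psi(V)\to\Psi(V')$ over $x$, and the latter corresponds to $\alpha$.
\item The operation $V\mapsto V^\flat$ commutes with restriction to the diagonal.
\item If $I$ is a singleton and $V$ is inflated from $\Gal(F)$, then $V^\flat=V$.
\item We have $(V_1\boxtimes V_2)^\flat=V_1^\flat\boxtimes V_2^\flat$.
\end{enumerate}
\end{lem}

\begin{proof}
Every step in the construction of $\Psi$ and $\eta$ is functorial and commutes with base change, and \eqref{eq:diag} takes the map induced by $\alpha^{\otimes\ell}$ to $\alpha$. This gives (a) and (b), by \S\ref{para:satake}(a,c). In case (c), the sheaf $\mathcal S_{NV}$ is the local system $V^{\otimes\ell}$ on the unit section, and \eqref{eq:diag} is equivariant for all of $\Gal(F)$.

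For (d), put $V=V_1\boxtimes V_2$. Over the disjoint locus, we have an equivariant isomorphism $\mathcal S_{NV}=\mathcal S_{NV_1}\boxtimes\mathcal S_{NV_2}$, and hence a cup product $Q(V_1)\boxtimes Q(V_2)\to Q(V)$. For large $m_1$ and $m_2$, restrict it to $\tau^{\le m_1}Q(V_1)\boxtimes\tau^{\le m_2}Q(V_2)$. Since $\boxtimes$ is right $t$-exact, applying $\pH^{m_1+m_2}$ gives a map
\[
\pH^{m_1}Q(V_1)\boxtimes\pH^{m_2}Q(V_2)\longrightarrow\pH^{m_1+m_2}Q(V).
\]
The function $\varepsilon$ is additive modulo $2$, so we obtain $\Psi(V_1)\boxtimes\Psi(V_2)\to\Psi(V)$. By \S\ref{para:satake}(b), this comes from a morphism $\mu\colon V_1^\flat\boxtimes V_2^\flat\to V^\flat$.

We compute $\mu$ by applying $c$. The restriction maps of Proposition \ref{prop:smith} commute with cup products. So over the disjoint locus, $c(\mu)$ is the cup product in even-degree cohomology of $\Gamma$, up to the Koszul signs that come from the shifts. Since the disjoint locus is dense and we are dealing with local systems, the same holds over all of $D'_I$. That cup product sends $v_1^{\otimes\ell}\otimes v_2^{\otimes\ell}$ to $(v_1\otimes v_2)^{\otimes\ell}$. Thus $\mu$ is the identity of $V_1\otimes V_2$, up to those signs. They depend only on the parities of $\langle2\rho,\nu_i\rangle$ and $\langle2\widetilde\rho,\nu_i\rangle$, which are locally constant on the two Hecke stacks. Therefore they define an automorphism of $V_1^\flat\boxtimes V_2^\flat$, and the identity map is itself equivariant.
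\end{proof}

\begin{prop}\label{prop:psi}
There is a homomorphism $\psi\colon\Lg G\to\Lg\tG$ over $\Lambda$ such that $V^\flat=V\circ\psi^I$ for all $I$ and $V$. It commutes with the projections to $\Gal(F)$, it is the identity on $\Gal(F')$, and it restricts to the conorm $T^\wedge\to\tT^\wedge$.
\end{prop}

\begin{proof}
Take $I$ to be a singleton. By Lemma \ref{lem:flat}, $V\mapsto V^\flat$ is a tensor functor that does not change underlying vector spaces. So it comes from a unique homomorphism $\psi$ \cite[Corollary 2.9]{DM}. By Lemma \ref{lem:flat}(c), $\psi$ commutes with the projections. It is the identity on $\Gal(F')$ because $\eta_V$ is an isomorphism of local systems on $D'$. The description of weights in \S\ref{para:norm} gives its restriction to $T^\wedge$.

For general $I$, Lemma \ref{lem:flat}(d) gives $V^\flat=V\circ\psi^I$ whenever $V$ is an external tensor product. Every $V$ embeds in such a product, as one sees by embedding it in copies of the regular representation. Now apply Lemma \ref{lem:flat}(a).
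\end{proof}

Thus $\psi$ plays the role of a pointwise conorm in the sense of \cite[\S8]{AL2}, except that it lives over the coefficient field and not over the ground field.

\section{Compatibility of conorms with excursion operators}\label{sec:exc}

An excursion datum $\dd=(I,V,\alpha,\beta,\gamma)$ for $\tG$ determines data
\[
N\dd=(I,NV,\alpha^{\otimes\ell},\beta^{\otimes\ell},\gamma)
\quad\text{and}\quad
\psi^*\dd=(I,V^\flat,\alpha,\beta,\gamma)
\]
for $\tG$ and $G$, respectively. Their values on parameters are
\begin{equation}\label{eq:values}
(N\dd)(\widetilde\varphi)=\prod_{j=0}^{\ell-1}\dd(\sigma^{-j}\circ\widetilde\varphi),
\qquad
(\psi^*\dd)(\varphi)=\dd(\psi\circ\varphi).
\end{equation}

\begin{prop}\label{prop:key}
Let $M$ be a $\Lambda$-representation of $\tG(F)\rtimes\Gamma$, and $M'$ one of $G(F)$. Let $r\colon M\to M'$ be a $G(F)$-map such that $r\circ\sigma=r$. Then $z_{N\dd}$ commutes with $\Gamma$ on $M$, and
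\[
r(z_{N\dd}\,m)=z_{\psi^*\dd}\,r(m)\qquad\text{for all }m\in M^\Gamma .
\]
\end{prop}

\begin{proof}
Since $\mathcal S_{NV}$ and $j_!M$ are $\Gamma$-equivariant, $\Phi_M(\mathcal S_{NV})$ is a lisse complex with an action of $\Gamma$. By \S\ref{para:hecke}, it comes from $[*/(\Gamma\times W_F^I)]$. The maps $\alpha^{\otimes\ell}$ and $\beta^{\otimes\ell}$ are $\Gamma$-equivariant too. So the three maps whose composite is $z_{N\dd}$ are morphisms in the derived category of $\Lambda[\Gamma]$-modules. This proves the first claim.

We next construct a restriction map. Let $i\colon\Bun_G\to\Bun_{\tG}$ be the natural map. The preimage of the trivial stratum is open, and consists of bundles with trivial Newton point. It therefore lies in the semistable locus, which is a disjoint union of open strata \cite[III.4.5]{FS}. So the trivial stratum of $\Bun_G$ is open and closed in this preimage, and $j_!(M|_{G(F)})$ is an equivariant direct summand of $i^*j_!M$. Projecting to it and applying $r$, we get an equivariant map $i^*j_!M\to j_!M'$, where $\Gamma$ acts trivially on the target. Pullback along $Y_G\to Y_{\tG}$ now gives an equivariant map
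\[
\Phi_M(\mathcal S_{NV})\longrightarrow\Phi_{M'}(\iota^*\mathcal S_{NV}),
\]
and hence a map $\Phi_M(\mathcal S_{NV})^{h\Gamma}\to\Phi_{M'}(Q(V))$.

Fix an even $n>0$ so large that Proposition \ref{prop:perverse} applies in all degrees $\geq n$. Compose the last map with those induced by $Q(V)\to Q^0(V)\to\tau^{\geq n}Q^0(V)$. This gives the first arrow of
\begin{equation}\label{eq:zigzag}
\Phi_M(\mathcal S_{NV})^{h\Gamma}\longrightarrow\Phi_{M'}\bigl(\tau^{\geq n}Q^0(V)\bigr)\longleftarrow\Phi_{M'}\bigl(\Psi^0(V)\bigr)[-n].
\end{equation}
The second arrow comes from the lowest perverse cohomology sheaf. Let
\[
E_1(V)\longrightarrow E_2(V)\longleftarrow E_3(V)
\]
denote the stalks at $x$ of the degree $n$ cohomology sheaves of \eqref{eq:zigzag}.

We claim that these three cohomology sheaves are lisse. For the outer two, this follows from \S\S\ref{para:tate} and \ref{para:hecke}. For the middle one, note that on a fixed bounded support the perverse and standard $t$-structures differ by a bounded amount, and that $\Phi_{M'}$ is left $t$-exact for the standard ones. So only finitely many of the sheaves $\pH^{n'}Q^0(V)$, $n'\geq n$, affect the cohomology in degree $n$. Each of them lies in $\Sat^I_G$, so $\Phi_{M'}$ takes it to a lisse complex. The claim follows.

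Consequently $W_F^I$ acts on each $E_s(V)$, and both arrows are equivariant. (It does not matter whether the intermediate complex $\Phi_{M'}(Q(V))$ is lisse.) The formation of \eqref{eq:zigzag} commutes with base change to $x$, where it is functorial for $\alpha$ and $\beta$ by Lemma \ref{lem:flat}(a). Thus, for $s=1,2,3$, we have operators
\[
e_s\colon E_s(\mathbf 1)\xrightarrow{\ \alpha\ }E_s(V)\xrightarrow{\ \gamma\ }E_s(V)\xrightarrow{\ \beta\ }E_s(\mathbf 1),
\]
and they commute with the arrows $E_1(\mathbf 1)\to E_2(\mathbf 1)\leftarrow E_3(\mathbf 1)$.

It remains to identify these. We have $Q(\mathbf 1)=Q^0(\mathbf 1)=\mathcal S_{\mathbf 1}\otimes R\Gamma(\Gamma,\Lambda)$. So if we use $u^{n/2}$ to identify $H^n(\Gamma,\Lambda)$ with $\Lambda$, our diagram becomes
\[
H^n(\Gamma,M)\xrightarrow{\ H^n(\Gamma,r)\ }M'\xleftarrow{\ \mathrm{id}\ }M'.
\]
By the first paragraph, $e_1$ is the map induced by $z_{N\dd}$. By Lemma \ref{lem:flat}(a), $e_3$ is the excursion operator for the summand of $V^\flat$ on which $\varepsilon=0$. The map $\alpha$ lands in that summand, so $e_3=z_{\psi^*\dd}$. Since the right-hand arrow is the identity, $e_2=e_3$. Evaluating on the class $m\cup u^{n/2}$ gives the result.
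\end{proof}

\section{Tate cohomology and parameters}\label{sec:tate}

\begin{para}[The Brauer homomorphism]\label{para:brauer}
The $\Gamma$-stable open pro-$p$ subgroups $\tK\subset\tG(F)$ form a basis of neighborhoods of the identity. Fix one, and put $K=\tK^\Gamma$. Let $\tH$ and $\mathcal H$ be the Hecke algebras over $k$ of $(\tG(F),\tK)$ and $(G^+(F),K)$, where $\tK$ and $K$ have volume one.

Since $\ell\neq p$, Glauberman's lemma \cite[13.8, 13.9]{I} shows that $(\tG(F)/\tK)^\Gamma=G^+(F)/K$, and that each $\Gamma$-stable double coset of $\tK$ meets $G^+(F)$ in exactly one double coset of $K$. Therefore restriction of functions is a surjection
\[
\Br\colon\tH^\Gamma\longrightarrow\mathcal H
\]
with kernel $\Tr(\tH)$. It is a ring homomorphism, because free orbits contribute multiples of $\ell$ to a convolution sum. This is the Brauer homomorphism of \cite{TV}, where the action described in the next lemma also originates.
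\end{para}

\begin{lem}\label{lem:brauer}
Let $\Pi$ be a $k$-representation of $\tG(F)\rtimes\Gamma$. Then $\Tate^i(\Gamma,\Pi^{\tK})=\Tate^i(\Gamma,\Pi)^K$, and each $h\in\tH^\Gamma$ acts on this space through $\Br(h)$. In particular, if $\Pi$ is admissible, then so is $\Tate^i(\Gamma,\Pi)$.
\end{lem}

\begin{proof}
Since $\Pi^{\tK}$ is a $\Gamma$-stable direct summand of $\Pi$, the left-hand side is a subspace of the right. The element $h$ acts as the map $\sum_{g\in\tG(F)/\tK}h(g)g$ from $\Pi^{\tK}$ to $\Pi$. The cosets not fixed by $\Gamma$ contribute a map of the form $\sum_j\sigma^j\theta\sigma^{-j}$, which vanishes on Tate cohomology. The remaining cosets give the action of $\Br(h)$.

Any class fixed by $K$ comes from $\Pi^{\tK_1}$ for some $\Gamma$-stable open normal subgroup $\tK_1$ of $\tK$. Apply the previous paragraph to $\tK_1$ and the idempotent that averages over $\tK$. We have $[\tK:\tK_1]\equiv[K:\tK_1^\Gamma]$ modulo $\ell$, so $\Br$ takes it to the idempotent that averages over $K$. Hence our class comes from $\Pi^{\tK}$.
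\end{proof}

An irreducible $k$-representation $\Pi$ of $\tG(F)$ is admissible, so it satisfies Schur's lemma. Since $\ell$th roots in $k$ are unique, it follows that $\Pi$ extends uniquely to $\tG(F)\rtimes\Gamma$ whenever its class is $\Gamma$-stable.

\begin{thm}\label{thm:main}
Let $i\in\{0,1\}$, and let $\Pi$ be a $k$-representation of $\tG(F)\rtimes\Gamma$.
\begin{enumerate}[(a)]
\item For each excursion datum $\dd$ for $\tG$, the endomorphism of $\Tate^i(\Gamma,\Pi)$ induced by $z_{N\dd}$ is $z_{\psi^*\dd}$.
\item Suppose that $\Pi$ is irreducible as a representation of $\tG(F)$. Then every irreducible $G(F)$-subquotient $\pi$ of $\Tate^i(\Gamma,\Pi)$ satisfies
\[
\varphi_{\Pi^{(\ell)}}=(\psi\circ\varphi_\pi)\semi .
\]
\end{enumerate}
\end{thm}

\begin{proof}
(a) It is enough to consider $K$-fixed vectors, for $\tK$ so small that $K\subset G(F)$. Apply Proposition \ref{prop:key} to the restriction of functions
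\[
r\colon\Lambda[\tG(F)/\tK]\longrightarrow\Lambda[G^+(F)/K]
\]
and to the characteristic function $m=1_{\tK}$. The function $h=z_{N\dd}1_{\tK}$ lies in $\tH^\Gamma$, and $\Br(h)=r(h)=z_{\psi^*\dd}1_K$. Now $z_{N\dd}$ acts on $\tK$-fixed vectors through $h$, and $z_{\psi^*\dd}$ acts on $K$-fixed vectors through $z_{\psi^*\dd}1_K$. The result follows from Lemma \ref{lem:brauer}.

(b) The class of $\Pi$ is $\Gamma$-stable, so $\sigma\circ\varphi_\Pi$ is conjugate to $\varphi_\Pi$ by transport of structure. By \eqref{eq:values} and \eqref{eq:frob}, $z_{N\dd}$ acts on $\Pi$ by the scalar $\dd(\varphi_\Pi)^\ell=\dd(\varphi_{\Pi^{(\ell)}})$. On the other hand, $z_{\psi^*\dd}$ acts on $\pi$ by $\dd(\psi\circ\varphi_\pi)$. By (a), these scalars agree for all $\dd$, and we conclude by \S\ref{para:exc}.
\end{proof}

\begin{rem}
Take $\tK$ to be the pro-unipotent radical of a $\Gamma$-stable parahoric subgroup. Then Lemma \ref{lem:brauer} identifies the $K$-fixed vectors in $\Tate^i(\Gamma,\Pi)$ with the Tate cohomology of a representation of a finite reductive group. In this sense the $p$-adic lifting restricts to a lifting for finite groups, as anticipated in \cite{AL2}. For the behavior of Lusztig series under such operations, see \cite[\S4]{BDR} and \cite{C}.
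\end{rem}

\section{Existence of lifts}\label{sec:exist}

We will use the finiteness theorem of Dat, Helm, Kurinczuk, and Moss \cite[Theorem 1.1]{DHKM}. It says that, over any noetherian $\mathbb Z_\ell$-algebra, the Hecke algebra of $\tG(F)$ with respect to a compact open subgroup is a finite module over its center, and that this center is a finitely generated algebra.

\begin{thm}\label{thm:exist}
Every irreducible $k$-representation $\pi$ of $G(F)$ is a subquotient of $\Tate^0(\Gamma,\Pi)$ for some irreducible $k$-representation $\Pi$ of $\tG(F)$ whose class is $\Gamma$-stable. In particular, $(\psi\circ\varphi_\pi)\semi$ is the parameter of an irreducible representation of $\tG(F)$.
\end{thm}

\begin{proof}
Since $G(F)$ is normal of finite index in $G^+(F)$, the representation $\pi$ occurs in an irreducible representation $\pi^+$ of $G^+(F)$. Choose $\tK$ such that $S=(\pi^+)^K$ is nonzero. Then $S$ is a finite-dimensional simple $\mathcal H$-module, which we regard as a simple $\tH^\Gamma$-module via $\Br$.

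Let $Z$ be the center of $\tH$. By the finiteness theorem and Noether's theorem on invariants, $Z^\Gamma$ is a finitely generated $k$-algebra, and $\tH$ is a finite $Z^\Gamma$-module. The annihilator $\nn$ of $S$ in $Z^\Gamma$ is a maximal ideal. By the Artin--Rees lemma, there is an $n$ such that
\[
\tH^\Gamma\cap\nn^n\tH\subseteq\nn\,\tH^\Gamma .
\]
Then $L=\tH/\nn^n\tH$ is a finite-dimensional module for $\tH\rtimes\Gamma$. If $h$ is in the kernel of the natural map $\tH^\Gamma\to\Tate^0(\Gamma,L)$, then $h-\Tr(y)\in\tH^\Gamma\cap\nn^n\tH$ for some $y\in\tH$. So that kernel lies in $\Tr(\tH)+\nn\,\tH^\Gamma$, which annihilates $S$. Therefore $S$ is a subquotient of $\Tate^0(\Gamma,L)$.

The functor $\Tate^0(\Gamma,-)$ is exact in the middle, so $S$ is a subquotient of $\Tate^0(\Gamma,L_1)$ for some composition factor $L_1$ of $L$. Let $L_0$ be a simple $\tH$-submodule of $L_1$. If the class of $L_0$ were not $\Gamma$-stable, then $L_1$ would be induced from $L_0$, and its Tate cohomology would vanish. So $L_0=\Pi^{\tK}$ for an irreducible $\Pi$ whose class is $\Gamma$-stable. By Clifford theory, $L_1$ is the tensor product of $\Pi^{\tK}$ with a simple $k[\Gamma]$-module, which must be trivial. By Lemma \ref{lem:brauer}, $S$ is a subquotient of $\Tate^0(\Gamma,\Pi)^K$. Hence $\pi^+$, and so also $\pi$, is a subquotient of $\Tate^0(\Gamma,\Pi)$. The last statement follows from Theorem \ref{thm:main}.
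\end{proof}

As in \cite[\S6]{AL2}, we can handle larger groups by passing through a subnormal series.

\begin{cor}
Let a finite $\ell$-group $\Delta$ act on $\tG$ by $F$-automorphisms, and put $H=(\tG^\Delta)^\circ$. A composition series of $\Delta$ gives a homomorphism $\psi_\Delta\colon\Lg H\to\Lg\tG$, which is a composite of homomorphisms as in Proposition \ref{prop:psi}. For each irreducible $k$-representation $\pi$ of $H(F)$, there is an irreducible $k$-representation of $\tG(F)$ with parameter $(\psi_\Delta\circ\varphi_\pi)\semi$.
\end{cor}

\begin{proof}
If $\Delta_0$ is a normal subgroup of index $\ell$, then $H$ is the identity component of the group of $\Delta/\Delta_0$-fixed points in $(\tG^{\Delta_0})^\circ$. Apply Theorem \ref{thm:exist} and induction. By \eqref{eq:values}, the intermediate semisimplifications do not affect the result.
\end{proof}

\begin{para}[Glauberman correspondents]\label{para:glauberman}
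Suppose that $K\subset G(F)$. Reduction modulo $\ell$ identifies the irreducible representations of a pro-$p$ group over $\Ql$ with those over $k$. The Glauberman correspondence is a bijection $\tau\mapsto\widetilde\tau$ from the irreducible representations of $K$ to the $\Gamma$-stable ones of $\tK$. It is characterized by the property that the character of $\widetilde\tau$, restricted to $K$, is congruent modulo $\ell$ to that of $\tau$, up to a sign \cite[13.14]{I}. It follows that the Brauer homomorphism for a small enough normal subgroup of $\tK$ takes the central idempotent of $\widetilde\tau$ to that of $\tau$. So by Lemma \ref{lem:brauer}, \emph{if $\Tate^i(\Gamma,\Pi)$ contains $\tau$, then $\Pi$ contains $\widetilde\tau$}. The twist $\widetilde\tau^{(\ell)}$ has character $g\mapsto\operatorname{tr}\widetilde\tau(g^\ell)$.

Excursion operators are defined over $\Zl$, compatibly with change of coefficients \cite[Chapter IX]{FS}. If they act on an irreducible $\Ql$-representation $\pi$ by elements of $\Zl$, let $\overline\varphi_\pi$ denote the semisimple parameter over $k$ given by the reductions of these scalars. This applies when $\pi$ is integral.
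\end{para}

\begin{cor}\label{cor:types}
Let $\pi$ be an irreducible, integral $\Ql$-representation of $G(F)$ that contains the irreducible representation $\tau$ of $K$. Then there is an irreducible $\Ql$-representation $\Pi$ of $\tG(F)$ that contains $\widetilde\tau^{(\ell)}$, and for which $\overline\varphi_\Pi$ is defined and equals $(\psi\circ\overline\varphi_\pi)\semi$.
\end{cor}

\begin{proof}
The reduction of $\pi$ has an irreducible subquotient that contains $\tau$, and its parameter is $\overline\varphi_\pi$. By Theorems \ref{thm:main} and \ref{thm:exist} and \S\ref{para:glauberman}, there is an irreducible $k$-representation $\Pi_0$ of $\tG(F)$ that contains $\widetilde\tau^{(\ell)}$ and has parameter $(\psi\circ\overline\varphi_\pi)\semi$.

Let $O$ be the ring of integers in a finite extension of $\mathbb Q_\ell$ over which $\sqrt q$ and $\widetilde\tau^{(\ell)}$ are defined. Let $A$ be the Hecke algebra over $O$ for the kernel of $\widetilde\tau^{(\ell)}$, and $e\in A$ the idempotent of $\widetilde\tau^{(\ell)}$. Let $Z'$ be the image of the center of $A$ in $eAe$. It is flat and finitely generated over $O$, and $eAe$ is a finite, faithful $Z'$-module. Since $e\Pi_0\neq0$, the center of $A$ acts on $\Pi_0$ through a homomorphism $Z'\to k$. By flatness, this lifts to a homomorphism $\chi\colon Z'\to\Zl$. The finite-dimensional algebra $eAe\otimes_{Z',\chi}\Ql$ is nonzero, so it has a simple module. That module is $e\Pi$ for an irreducible $\Ql$-representation $\Pi$. The excursion operators act on $\Pi$ through $\chi$, and so their eigenvalues reduce to those on $\Pi_0$.
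\end{proof}

\begin{example}
Suppose that $p$ is odd, $\ell=2$, $\tG=\GL_{2n}$, and $G=\Sp_{2n}$. This is one of the cases in \cite[Table 11.1]{AL2}. We can take $F'=F$, and the cyclotomic twist is trivial. By Proposition \ref{prop:psi}, $\psi$ is a representation of $\SO_{2n+1}$ in characteristic two whose weights are the $2n$ nonzero weights of the standard representation $\mathrm{std}$. So each irreducible mod $2$ representation $\pi$ of $\Sp_{2n}(F)$ occurs in the Tate cohomology of a self-dual irreducible representation $\Pi$ of $\GL_{2n}(F)$, and for every such $\Pi$ we have
\[
(\mathrm{std}\circ\varphi_\pi)\semi\cong\varphi_{\Pi^{(2)}}\oplus1 .
\]

Now let $\pi$ be a cuspidal irreducible $\overline{\mathbb Q}_2$-representation, which is automatically integral. Suppose that it contains the restriction to $K$ of a $\Gamma$-stable character $\theta$ of $\tK$. The wild inertia group $P_F$ is pro-$p$, so its representations are determined by their reductions modulo $2$. Thus Corollary \ref{cor:types} gives an irreducible representation $\Pi$ of $\GL_{2n}(F)$ that contains $\theta^2$, and such that
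\[
\mathrm{std}\circ\varphi_\pi|_{P_F}\cong\varphi_\Pi|_{P_F}\oplus1
\]
in characteristic zero. This has the same shape, including the squaring of $\theta$, as the ramification theorem that Blondel, Henniart, and Stevens \cite{BHS} prove for Arthur's parameters.
\end{example}

\begin{example}
Theorems \ref{thm:main} and \ref{thm:exist} give functorial liftings from $G_2$ to $\mathrm{Spin}_8$ modulo $3$, and from $F_4$ to $E_6$ and from $\mathrm{Spin}_9$ to $F_4$ modulo $2$. If $F$ contains the relevant roots of unity, they give liftings from $\mathrm{SL}_3$ to $G_2$ modulo $3$, and from the subgroup of type $A_4\times A_4$ to $E_8$ modulo $5$. In each case, the only condition on the residual characteristic is that it differ from the modulus.
\end{example}

\end{document}
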